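\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[all]{xy}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\FF}{\mathfrak{F}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\ch}{\mathrm{ch}}

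\title{K3 surfaces of genus 27 and determinantal sums of powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A general quartic form in four variables is a sum of ten fourth powers. We show that the decompositions whose ten points are cut out by the maximal minors of a $5\times 3$ matrix of linear forms are parametrized by K3 surfaces of genus 27, and that the general K3 surface of this genus arises in this way. We deduce that the moduli space of K3 surfaces of genus 27 is unirational and that its universal surface is rational.
\end{abstract}

\maketitle

\section*{Introduction}

\noindent
A general plane sextic is a sum of ten sixth powers in a two-dimensional family of ways. Mukai discovered that this family is a K3 surface of genus 20, and that the general K3 surface of genus 20 is obtained in this manner \cite{Mu20,RS}. Such descriptions can exist in only finitely many genera, because the moduli space $\FF_g$ of primitively polarized K3 surfaces of degree $2g-2$ is of general type for $g\geq 63$ \cite{GHS}. Deciding for which $g$ the space $\FF_g$ is unirational is a long-standing problem. We settle the case $g=27$.

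\medskip\noindent
Our starting point is a general quartic form $f$ in four variables. It is also a sum of ten powers, but now the decompositions form a fivefold. Each of them is a set of ten points in $\PP^3$, and we cut the fivefold down to a surface by asking that this set be \textit{determinantal}.

\medskip\noindent
To be precise, let $N$ be the moduli space of stable $5\times 3$ matrices of linear forms on $\PP^3$, up to row and column operations. It is a smooth projective variety of dimension 27, whose Picard group has an ample generator $H$. A general matrix $M\in N$ drops rank at ten points. We set
$$Z_f:=\{M\in N \mid \text{the $3\times 3$ minors of $M$ are apolar to $f$}\}.$$

\begin{introthm}\label{thmA}
There is a dense open $\PGL_4$-invariant set $U$ of quartic forms in four variables with the following properties.
\begin{enumerate}
\item For $f\in U$ the set $Z_f$ is non-empty, and each of its connected components is a K3 surface on which $H$ is a primitive polarization of degree $52$.
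\item A general polarized K3 surface of genus $27$ is a component of $Z_f$ for some $f\in U$, and $f$ is unique up to projective equivalence.
\end{enumerate}
\end{introthm}

\noindent
The pairs $(M,f)$ in which $M$ is sufficiently nondegenerate form an irreducible variety $\cZ$ with two projections:
$$\xymatrix{ & \cZ \ar[dl]_{\PP^9\text{-bundle}} \ar[dr]^{\text{fibers } Z_f} & \\ N^\circ & & \PP^{34}.}$$
Theorem \ref{thmA} describes the right side of this diagram. To understand the left side, we read $M$ as a $5\times 4$ matrix of linear forms on $\PP^2$, where it defines ten general points. Comparing the two sides identifies the birational type of the universal K3 surface $\FF_{27,1}$, the moduli space of triples $(S,H,p)$ with $(S,H)\in\FF_{27}$ and $p\in S$.

\begin{introcor}\label{corB}
The universal K3 surface $\FF_{27,1}$ is rational. In particular, $\FF_{27}$ is unirational.
\end{introcor}

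\noindent
The proof rests on one observation. Each point $v$ where $M$ drops rank singles out a $2\times2$ block of $M$, and apolarity forces the determinant of this block to be a quadric that depends only on $f$ and $v$ (Lemma \ref{quadric}). This yields a linear relation among tautological divisor classes. The relation keeps $Z_f$ away from most degenerate matrices, and it also determines all the Chern numbers of $Z_f$. No computer calculation is needed.

\subsection*{Related results}
\noindent
Mukai proved that $\FF_g$ is unirational for $g\leq 13$ and $g=16,18,20$; see \cite{Mu10,Mu20,Mu16} and the references there. Genus 14 is due to Nuer \cite{Nu}, and Farkas and Verra showed that $\FF_{14,1}$ is rational and that $\FF_{22}$ is unirational \cite{FV14,FV22}. Meng recently settled genus 21 \cite{Me}. We have not found a published unirationality result for any $g\geq 23$.

The closest precedents for our construction are two models of Mukai: the variety of sums of powers in genus 20, and his model in genus 16, which is a zero locus in the moduli space of $2\times 3$ matrices of linear forms on $\PP^3$ \cite{Mu16}. Recovering the linear algebra data from rigid vector bundles on the surface is also his method. Reading a matrix of linear forms as a matrix on another projective space is a classical device; see \cite{EP} and \cite[\S1.1]{LLV}.

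\subsection*{Organization}
\noindent
Section \ref{S1} fixes notation and constructs $\cZ$. Section \ref{S2} shows that $Z_f$ is a smooth projective surface when $f$ is general, and Section \ref{S3} computes its invariants. Section \ref{S4} recovers $f$ from the surface and completes the proofs of Theorem \ref{thmA} and Corollary \ref{corB}.

\section{Preliminaries}\label{S1}

\noindent
We work over $\CC$, and projective spaces and bundles parametrize lines. Fix vector spaces $E,V,F$ of dimensions $3,4,5$, and write $\PP^2=\PP(E)$ and $\PP^3=\PP(V)$.

\medskip\noindent
The coordinate ring $R=\mathrm{Sym}\,V^*$ of $\PP^3$ acts on $\mathrm{Sym}\,V$ by differentiation, denoted by $\circ$. A homogeneous ideal $I\subset R$ is \textit{apolar} to $f\in S^4V$ if $I\circ f=0$ or, equivalently, if $I_4\circ f=0$. The ideal of a finite set of points $[v_i]$ is apolar to $f$ exactly when $f$ is a linear combination of the $v_i^4$. We call $f$ \textit{nondegenerate} if the catalecticant map
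$$C_f:R_2\to S^2V,\qquad q\mapsto q\circ f,$$
is bijective.

\subsection{Two readings of a tensor}
A linear map $M:V\otimes E\to F$ is a $5\times 3$ matrix of linear forms on $\PP^3$, and also a $5\times 4$ matrix of linear forms on $\PP^2$. Let $I_M\subset R$ be the ideal of maximal minors of the first matrix, and let $\Gamma_M\subset\PP^3$ be its zero scheme. We say that $M$ is apolar to $f$ if $I_M$ is. The incidence scheme
$$\Lambda_M:=\{(e,v)\in\PP^2\times\PP^3\mid M(v\otimes e)=0\}$$
is never empty, and it projects onto the degeneracy loci of both matrices. For general $M$, Bertini's theorem shows that $\Lambda_M$ and both degeneracy loci consist of ten reduced points.

\begin{lem}\label{plane}
Sending $M$ to its degeneracy locus in $\PP^2$ defines a dominant rational map $\Hom(V\otimes E,F)\dashrightarrow \Hilb^{10}(\PP^2)$. Its general fiber is a free orbit of $(\GL(V)\times\GL(F))/\CC^*$.
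\end{lem}
\begin{proof}
By the Hilbert--Burch theorem \cite[Thm. 20.15]{Ei}, the $5\times4$ matrix gives the minimal free resolution of the ideal of the ten points. This resolution is unique up to isomorphism. An automorphism of it acts on the ideal by a scalar, hence by the same scalar on the five generators and on the four syzygies. Thus the fibers are free orbits, of dimension $40$, and the image has dimension $60-40=20$.
\end{proof}

\subsection{The moduli space of matrices}
For a subspace $E'\subset E$, write $VE':=M(V\otimes E')$. The tensor $M$ is \textit{stable} if
$$\dim VE'\geq 2,\ 4,\ 5\qquad\text{whenever}\qquad \dim E'=1,\ 2,\ 3,$$
respectively. This is stability for representations of the Kronecker quiver with four arrows. Since $3$ and $5$ are coprime, the stable tensors modulo $\GL(E)\times\GL(F)$ form a fine moduli space $N$, which is smooth, projective and irreducible of dimension $27$ \cite{Ki}. It carries a universal tensor $V\otimes\cE\to\cF$.

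The variety $N$ is a free quotient of an open subset of a vector space, so its line bundles come from characters of the group. Hence $\mathrm{Pic}(N)$ is generated by the ample class $H=3c_1(\cF)-5c_1(\cE)$. After twisting $\cE$ and $\cF$ by a common line bundle, we may assume that
$$c_1(\cE)=H,\qquad c_1(\cF)=2H.$$
The quotient construction also gives the exact sequence
\begin{equation}\label{tangent}
0\to\OO_N\to(\cE^*\otimes\cE)\oplus(\cF^*\otimes\cF)\to V^*\otimes\cE^*\otimes\cF\to T_N\to0,
\end{equation}
so that $c_1(T_N)=4H$.

\medskip\noindent
We will use the following elementary fact: if all matrices in a linear space have rank at most one, then either their kernels contain a common hyperplane or their images lie in a common line.

\begin{lem}\label{block}
Let $M$ be stable, let $e\in E$ be non-zero, and let $F'\subset F$ be a three-dimensional subspace containing $Ve$. In bases that begin with $e$ and with a basis of $F'$, the $5\times 3$ matrix has the form
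\begin{equation}\label{blockform}
M=\begin{pmatrix} l & P\\ 0 & Q\end{pmatrix},
\end{equation}
where $l=(l_1,l_2,l_3)^T$ and $Q$ has size $2\times 2$. Then $\det Q\neq0$, and $l_i\det Q\in I_M$ for all $i$.
\end{lem}
\begin{proof}
The product $l_i\det Q$ is the minor on the rows $i,4,5$. Suppose that $\det Q=0$. If the values of $Q$ have a common kernel, then some plane $E'\ni e$ satisfies $VE'\subset F'$. If their images lie in a common line, then $\dim VE\leq4$. Both contradict stability.
\end{proof}

\subsection{The incidence variety}
If $\Lambda_M$ is finite, then $M$ is stable. Indeed, for a subspace $E'$ violating stability, $\Lambda_M\cap(\PP(E')\times\PP^3)$ is cut out by fewer than $\dim E'+2$ bilinear equations, so it has positive dimension. Let $N^\circ\subset N$ be the dense open set where $\Lambda_M$ is finite.

For $M\in N^\circ$ the scheme $\Gamma_M$ is finite, so the Eagon--Northcott complex
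$$0\to R(-5)^6\to R(-4)^{15}\to R(-3)^{10}\to I_M\to0$$
is exact \cite[Thm. A2.10]{Ei}. Therefore $I_M$ is saturated, $\Gamma_M$ has length ten and lies on no quadric, and $\dim (I_M)_4=25$. In particular, if $\Gamma_M=\{v_1,\dots,v_{10}\}$ is reduced, then the squares $v_i^2$ form a basis of $S^2V$.

The spaces $(I_M)_4$ form a subbundle $\cJ\subset R_4\otimes\OO_{N^\circ}$. In the relative Eagon--Northcott complex, the generators are $\wedge^3\cF^*\otimes\det\cE$ and the first syzygies are $\wedge^4\cF^*\otimes\cE\otimes\det\cE$. Its part of degree four is thus
\begin{equation}\label{EN}
0\to(\cE\otimes\cF)(-H)\to V^*\otimes(\wedge^2\cF)(-H)\to\cJ\to0,
\end{equation}
which gives $c_1(\cJ)=-8H+4H=-4H$. We define
$$\cZ:=\PP(\cJ^\perp)=\{(M,f)\in N^\circ\times\PP(S^4V)\mid M\text{ is apolar to }f\}.$$
This is a $\PP^9$-bundle over $N^\circ$, so it is smooth and irreducible of dimension $36$. Its fiber over $f\in\PP(S^4V)=\PP^{34}$ is the zero scheme of the section of $\cJ^*$ defined by $f$, and it is supported on $Z_f\cap N^\circ$.

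\section{Matrices apolar to a general quartic}\label{S2}

\noindent
This section proves that, for general $f$, the closed set $Z_f\subset N$ lies in $N^\circ$ and is not empty. We begin with the observation mentioned in the introduction. If $M$ is stable and $\dim Ve=3$, we write $q_e$ for the non-zero quadric $\det Q$ of Lemma \ref{block} with $F'=Ve$.

\begin{lem}\label{quadric}
Let $M$ be stable and apolar to $f$, and let $(e,v)\in\Lambda_M$ with $\dim Ve=3$. Then $C_f(q_e)$ is a multiple of $v^2$. It is non-zero if $f$ is nondegenerate.
\end{lem}
\begin{proof}
The linear forms $l_1,l_2,l_3$ in \eqref{blockform} are independent and vanish at $v$. By Lemma \ref{block} they annihilate $q_e\circ f$, which is therefore a multiple of $v^2$. The last claim holds because $q_e\neq0$.
\end{proof}

\noindent
For a subvariety $B\subset N$, let $\Lambda_B\subset\PP(\cE|_B)\times\PP^3$ be the family of the schemes $\Lambda_M$. We denote the tautological line subbundles by $\OO(-\xi)\subset\cE$ and $\OO(-t)\subset V\otimes\OO$.

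\begin{cor}\label{relation}
Let $f$ be nondegenerate, and let $B\subset Z_f$ be a subvariety such that $\dim Ve\geq3$ for all $M\in B$ and all $e\neq0$. Then the following holds in the Picard group of $(\Lambda_B)_{\mathrm{red}}$:
$$3t=2\xi+H.$$
\end{cor}
\begin{proof}
On this scheme the spaces $Ve$ form a subbundle $\mathcal V\subset\cF$, isomorphic to $(V/\OO(-t))\otimes\OO(-\xi)$. Hence $c_1(\mathcal V)=t-3\xi$. The quadrics $q_e$ span a line subbundle of $R_2\otimes\OO$, whose dual has class
$$c_1(\cF/\mathcal V)-c_1(\cE/\OO(-\xi))=(2H-t+3\xi)-(H+\xi)=H-t+2\xi.$$
By Lemma \ref{quadric}, $C_f$ carries this subbundle isomorphically onto $\OO(-2t)\subset S^2V\otimes\OO$. Thus $H-t+2\xi=2t$.
\end{proof}

\subsection{Degenerate matrices}
We treat separately the matrices with and without a vector $e$ such that $\dim Ve=2$.

\begin{lem}\label{finite}
Let $M$ be stable and apolar to a nondegenerate quartic. If $\dim Ve\geq3$ for all $e\neq0$, then $\Lambda_M$ is finite.
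\end{lem}
\begin{proof}
The $5\times4$ matrix has constant rank three along its degeneracy locus, so $(\Lambda_M)_{\mathrm{red}}$ embeds in $\PP^2$. By Corollary \ref{relation} with $B=\{M\}$, every integral curve $C\subset\Lambda_M$ satisfies $3\,t\cdot C=2\deg C$, where the degree is taken in $\PP^2$. In particular, $\Lambda_M$ contains no line of $\PP^2$. This has two consequences. First, the projection $\Lambda_M\to\PP^3$ is injective, since its fibers are linear spaces. Second, some $4\times4$ minor is non-zero, so $\deg C\leq4$.

Any such $C$ is therefore a plane cubic with $t\cdot C=2$. A line bundle of degree two on an integral plane cubic has exactly two independent sections. Hence $C$ maps two-to-one onto a line of $\PP^3$, which contradicts injectivity.
\end{proof}

\begin{lem}\label{special}
A general quartic $f$ is not apolar to any stable $M$ which has a vector $e$ with $\dim Ve=2$.
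\end{lem}
\begin{proof}
Suppose that $f$ is nondegenerate and apolar to such an $M$. In suitable bases the first column of $M$ is $(x,y,0,0,0)^T$, with $x$ and $y$ independent. Let $L=\{x=y=0\}\subset V$. Let $M'=(m_{ij})$ be the lower right $3\times2$ block, and let $q_1,q_2,q_3$ be its signed minors. Applying Lemma \ref{block} to all $F'\supset Ve$, we find that the $q_i$ are linearly independent and that $xq_i,\,yq_i\in I_M$. Consequently
\begin{equation}\label{inL}
q_i\circ f\in S^2L\qquad (i=1,2,3).
\end{equation}

The $q_i$ have no common factor. Otherwise $q_i=n\,n_i$, with $n$ linear and $n_1,n_2,n_3$ independent linear forms vanishing at some point $w$. Then $(xn)\circ f$ and $(yn)\circ f$ are annihilated by every $n_i$. Both are thus multiples of $w^2$, and $f$ is degenerate.

By the Hilbert--Burch theorem, the ideal $(q_1,q_2,q_3)$ has the resolution $0\to R(-3)^2\to R(-2)^3$. So the quartics apolar to it form a vector space of dimension $35-30+8=13$. As in Lemma \ref{plane}, the orbit of $M'$ under $\GL_3\times\GL_2$ has dimension $12$.

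We now count the triples $(L,M',f)$ that satisfy \eqref{inL}, where $M'$ has independent minors without a common factor and $f\in S^4V$. The pairs $(L,M')$ depend on $4+24$ parameters. For a fixed pair, the linear map
$$f\mapsto(q_i\circ f)_i\in(S^2L)^{\oplus3}$$
has a kernel of dimension $13$. Since $\sum_i m_{ij}q_i=0$, its image lies in the kernel of
$$\mu:(S^2L)^{\oplus3}\to L^{\oplus2},\qquad (g_i)_i\mapsto\Big(\sum_i m_{ij}\circ g_i\Big)_j.$$
The transpose of $\mu$ is multiplication by the restricted matrix $M'|_L$. There are two cases.
\begin{itemize}
\item If $M'|_L$ has generic rank two, then $\mu$ is surjective. These triples form a set of dimension at most $28+13+5=46$.
\item Otherwise $M'|_L$ is a pencil of matrices with a common kernel or a common image. Such pencils depend on at most $7$ parameters out of $12$. These triples form a set of dimension at most $23+13+9=45$.
\end{itemize}
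Condition \eqref{inL} depends only on the orbit of $M'$. Hence the forms $f$ that occur lie in a set of dimension at most $46-12=34<\dim S^4V$.
\end{proof}

\subsection{Existence of apolar matrices}
Although ten general points of $\PP^3$ are not determinantal, nine of the points can be prescribed.

\begin{lem}\label{nine}
Nine general points of $\PP^3$ are contained in $\Gamma_M$ for some $M\in N^\circ$.
\end{lem}
\begin{proof}
Every matrix in $N^\circ$ can be put in the form \eqref{blockform}, so the general matrix of this form lies in $N^\circ$. After a change of coordinates in $V$, we may fix the entries of $Q$ to be the four coordinates, keeping $l$ and $P$ general. On the quadric $X=\{\det Q=0\}\cong\PP^1\times\PP^1$, the kernel of $Q$ is spanned by the vector $a$ of coordinates on one factor. The matrix $M$ drops rank at every point of $X$ where the $3\times2$ matrix $(l,Pa)$ does.

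The entries of $l$ and $Pa$ are general forms of bidegrees $(1,1)$ and $(2,1)$. Thus $(l,Pa)$ drops rank on a reduced finite set $Y\subset X$, with a resolution
$$0\to\OO_X(-1,-1)\oplus\OO_X(-2,-1)\to\OO_X^{\oplus3}\to\mathcal I_Y(3,2)\to0.$$
Comparing second Chern classes, $Y$ has $2+3+4=9$ points. The bundle on the left has no cohomology, so the map on the right is the evaluation of global sections. Therefore $Y$ determines $(l,Pa)$ up to automorphisms of the two bundles, and the sets $Y$ depend on at least $(12+18)-(4+9-1)=18$ parameters. So $Y$ is a general set of nine points of $X$. Since nine general points of $\PP^3$ lie on a smooth quadric, the lemma follows.
\end{proof}

\begin{prop}\label{surface}
If $f$ is general, then $Z_f$ is a non-empty smooth projective scheme of pure dimension two. It is contained in $N^\circ$, and its normal bundle is $\cJ^*|_{Z_f}$. Moreover, $\dim Ve\geq3$ for all $M\in Z_f$ and all $e\neq0$.
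\end{prop}
\begin{proof}
Let $W\subset\PP^{34}$ be the closure of the image of $\cZ$. By Lemma \ref{nine}, it contains the closure $\sigma_9$ of the set of sums of nine fourth powers. It is classical that $\sigma_9$ is a hypersurface \cite{BO}; we recall why. By Terracini's lemma, we must show that the only quartic surface singular at nine general points is the double of the quadric $X$ through them. On the elliptic quartic curve through any eight of the points $p_i$, the line bundle $\OO(4)(-2\sum p_i)$ is non-trivial of degree zero. So the quartic surface contains all nine of these curves. It then contains $X$, and the residual quadric passes through the nine points.

All forms in $\sigma_9$ are degenerate. On the other hand, if $M\in N^\circ$ and $\Gamma_M=\{v_1,\dots,v_{10}\}$ is reduced, then $\sum v_i^4\in W$ is nondegenerate, because the $v_i^2$ form a basis of $S^2V$. As $W$ is irreducible, $W=\PP^{34}$.

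By generic smoothness, the general fiber of $\cZ\to\PP^{34}$ is smooth of pure dimension two. It is the zero scheme of a section of $\cJ^*$ and has codimension $25$, which gives the normal bundle. Lemmas \ref{finite} and \ref{special} show that this fiber is all of $Z_f$, and they give the last claim. Finally, $Z_f$ is projective because it is closed in $N$.
\end{proof}

\section{Invariants of the surface $Z_f$}\label{S3}

\noindent
Throughout this section $f$ is general and $S$ is a connected component of $Z_f$. We keep the symbols $H,\cE,\cF$ for the restrictions to $S$, and set
$$d=H^2>0,\qquad\alpha=c_2(\cE),\qquad\beta=c_2(\cF).$$
We compute these numbers on the surface $\Sigma:=\Lambda_S$, which is finite over $S$.

\begin{lem}\label{numbers}
The following intersection numbers hold on $\Sigma$:
\begin{align*}
t^2&=-3d-5\alpha+3\beta, & t\cdot H&=2d,\\
t\cdot\xi&=-2d-10\alpha+3\beta, & \xi\cdot H&=-2d,\\
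\xi^2&=2d-10\alpha+\beta, & H^2&=10d.
\end{align*}
\end{lem}
\begin{proof}
Inside the sevenfold $\PP(\cE)\times\PP^3$, the surface $\Sigma$ is the zero scheme of a section of $\cF(\xi+t)$, and it has the expected codimension. Hence
$$[\Sigma]=(\xi+t)^5+2H(\xi+t)^4+c_2(\cF)(\xi+t)^3.$$
The classes $\xi^2,\xi^3,\xi^4$ push forward to the Segre classes $1$, $-H$, $H^2-c_2(\cE)$ on $S$. Taking coefficients of $t^3$, we obtain
\begin{align*}
t^2&=5(d-\alpha)-8d+3\beta, & t\cdot H&=-10d+12d,\\
t\cdot\xi&=10(d-\alpha)-12d+3\beta, & \xi\cdot H&=-10d+8d,\\
\xi^2&=10(d-\alpha)-8d+\beta, & H^2&=10d. \qedhere
\end{align*}
\end{proof}

\noindent
On a K3 surface we write $v=(\mathrm{rk},\,c_1,\,\ch_2+\mathrm{rk})$ for the Mukai vector of a sheaf. The next result, together with Proposition \ref{surface}, is part (1) of Theorem \ref{thmA}.

\begin{theorem}\label{K3}
The surface $S$ is a K3 surface, $H$ is primitive with $H^2=52$, and
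$$v(\cE)=(3,H,9),\qquad v(\cF)=(5,2H,21).$$
Moreover, $t^2=8$ on $\Sigma$.
\end{theorem}
\begin{proof}
By Corollary \ref{relation}, the class $3t-2\xi-H$ is numerically trivial on $\Sigma$. Intersecting it with $t$ and with $\xi$ gives
$$-7d+5\alpha+3\beta=0,\qquad -8d-10\alpha+7\beta=0.$$
Therefore $(d,\alpha,\beta)=(13k,5k,22k)$ for some rational number $k>0$. Thus $\ch_2(\cE)=\frac32k$ and $\ch_2(\cF)=4k$, and we find
\begin{align*}
\ch_2(\cE^*\otimes\cE)&=6\ch_2(\cE)-d=-4k,\\
\ch_2(\cF^*\otimes\cF)&=10\ch_2(\cF)-4d=-12k,\\
\ch_2(\cE^*\otimes\cF)&=5\ch_2(\cE)+3\ch_2(\cF)-2d=-\tfrac{13}{2}k,\\
\ch_2\big((\cE\otimes\cF)(-H)\big)&=5\ch_2(\cE)+3\ch_2(\cF)-\tfrac32d=0,\\
\ch_2\big((\wedge^2\cF)(-H)\big)&=3\ch_2(\cF)-d=-k.
\end{align*}
The sequences \eqref{tangent} and \eqref{EN} now yield $\ch_2(T_N|_S)=-10k$ and $\ch_2(\cJ^*|_S)=-4k$.

Since $\det T_N$ and $\det\cJ^*$ are both $\OO(4H)$, the canonical bundle of $S$ is trivial. So $S$ is an abelian surface or a K3 surface. Its Euler number is $c_2(S)=-\ch_2(T_S)=6k>0$. Hence $S$ is a K3 surface and $k=4$, which gives all the stated numbers. Finally, $H$ is primitive: otherwise $H=2H'$ with $(H')^2=13$, whereas the intersection form of $S$ is even.
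\end{proof}

\noindent
By Riemann--Roch, it follows that
\begin{equation}\label{chi}
\chi(\cE,\cE)=\chi(\cF,\cF)=2,\qquad\chi(\cE,\cF)=\chi(\cF,\cE)=4.
\end{equation}

\section{Recovering the quartic from the K3 surface}\label{S4}

\noindent
This section shows that $(S,H)$ determines the bundles $\cE$ and $\cF$, then the space $V$, and finally the form $f$. At this stage we do not know that $S$ has Picard number one. We get around this by working over the function field of the family, where the Picard group is easy to compute.

\begin{prop}\label{recover}
Let $f$ be general and let $S$ be a connected component of $Z_f$. Then:
\begin{enumerate}
\item $\cE$ and $\cF$ are slope-stable with respect to $H$;
\item the natural map $V\to\Hom(\cE,\cF)$ is an isomorphism;
\item a quartic apolar to every $M\in S$ is a multiple of $f$.
\end{enumerate}
\end{prop}
\begin{proof}
Over a dense open set $U\subset\PP^{34}$ the map $\cZ_U\to U$ is smooth and projective. Let $\cZ_U\to\widetilde U\to U$ be its Stein factorization. The variety $\widetilde U$ is irreducible and finite over $U$, and it parametrizes the surfaces $S$. Put $K=\CC(\widetilde U)$, and let $S_K$ be the generic fiber over $\widetilde U$. The three claims are open conditions, so it suffices to prove them on $S_{\overline K}$. We use two facts.

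\begin{itemize}
\item[(a)] \textit{The group $\mathrm{Pic}(S_K)$ is generated by $H$.} Indeed, it is a quotient of $\mathrm{Pic}(\cZ)$, which is generated by $H$ and a class pulled back from $\PP^{34}$. We measure slopes in units of $H^2$, so a sheaf on $S_K$ of rank $r$ with $c_1=cH$ has slope $c/r$. Harder--Narasimhan filtrations commute with field extension, so slope-semistability can be tested over $K$.

\item[(b)] \textit{The surface $\Sigma_{\overline K}$ is smooth, and on each of its components $t^2>0$ and $\xi\cdot H=-\frac15H^2$.} Indeed, $\Lambda_{N^\circ}$ is smooth and irreducible, because its pullback to the space of tensors is open in a vector bundle over $\PP^2\times\PP^3$. Its pullback to $\cZ$ is then smooth and irreducible as well. So $\Sigma_{\overline K}$ is smooth and its components are Galois conjugate, and we apply Lemma \ref{numbers} and Theorem \ref{K3}.
\end{itemize}

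\noindent
Note also that the generic point of $S_K$ maps to the generic point of $N$.

\medskip\noindent
(1) Suppose that $\cE$ is not semistable. By (a), it has a non-zero semistable quotient $\cG$ of slope at most $0$. The ten vectors $e$ attached to the generic matrix span $E$, by Lemma \ref{plane}. Hence the composition $\OO(-\xi)\to\cE\to\cG$ is non-zero on some component of $\Sigma_{\overline K}$. The pullback of $\cG$ to this finite cover is still semistable \cite[Lem. 3.2.2]{HL}, while $\OO(-\xi)$ has slope $1/5$ by (b). This is a contradiction. So $\cE$ is semistable, and it is stable over $\overline K$ because $\gcd(3,52)=1$.

As a consequence, every saturated subsheaf of slope $1/3$ in $\overline K^n\otimes\cE$ has the form $A\otimes\cE$ for a linear subspace $A\subset\overline K^n$.

Now suppose that $\cF$ has a torsion-free quotient $\cG$ of slope less than $2/5$, defined over $K$. The map $V\otimes\cE\to\cF$ is surjective, so the slope of $\cG$ is at least $1/3$. By (a), $\cG$ has rank three and slope $1/3$. The kernel of $V\otimes\cE\to\cG$ is then $A\otimes\cE$ with $\dim A=3$, and every element of $A$ maps $\cE$ into a subsheaf of rank two of $\cF$. This says that the generic matrix drops rank along a plane, which is false. So $\cF$ is semistable, and it is stable over $\overline K$ because $\gcd(5,104)=1$.

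\medskip\noindent
(2) The map is injective because $\Lambda_M$ is finite. If it is not surjective, choose a five-dimensional $K$-subspace $V'\subset\Hom(\cE,\cF)$ containing $V$, and let $\cK$ be the kernel of the surjection $V'\otimes\cE\to\cF$. This is a vector bundle of rank $10$ with $c_1=3H$, and $\Hom(\cE,\cK)=0$.

A destabilizing subsheaf of $\cK$ over $K$ has slope $c/r$ with $3/10<c/r\leq1/3$ and $r\leq9$. This forces $c/r=1/3$. Its saturation would then be a sum of copies of $\cE$, which is impossible. Thus $\cK$ is semistable.

Over $\overline K$, the ratio of degree to rank of $\cK$ is $156/10=78/5$. So its slope-stable Jordan--H\"older factors have rank divisible by five, and there are at most two of them. The space of maps between two such factors has dimension at most one. Therefore $\dim\Hom(\cK,\cK)\leq4$, and Serre duality gives $\chi(\cK,\cK)\leq8$. But \eqref{chi} gives $\chi(\cK,\cK)=50-40+2=12$, a contradiction.

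\medskip\noindent
(3) Let $f'$ be apolar to every $M\in S_{\overline K}$, and let $D\subset\PP^3$ be the image of $\Sigma_{\overline K}$. By (b), $D$ is a union of surfaces, so it is connected. Lemma \ref{quadric}, applied to both $f$ and $f'$, shows that $v^2$ is an eigenvector of the operator $C_{f'}C_f^{-1}$ for every $v\in D$. The eigenvalue is constant because $D$ is connected. The squares $v^2$ span $S^2V$, since $D$ contains a reduced $\Gamma_M$. Hence $C_{f'}$ is a multiple of $C_f$, and $f'$ is a multiple of $f$.
\end{proof}

\subsection{The moduli map}
Choose a dense open $\PGL(V)$-invariant set $U\subset\PP^{34}$ over which $\cZ_U\to U$ is smooth and projective, and the conclusions of Proposition \ref{surface}, Theorem \ref{K3} and Proposition \ref{recover} hold. We obtain a $\PGL(V)$-invariant morphism
$$\Phi:\cZ_U\to\FF_{27,1},\qquad (M,f)\mapsto(S,H,M),$$
where $S$ is the component of $Z_f$ through $M$.

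\begin{theorem}\label{birational}
The morphism $\Phi$ is dominant, and its non-empty fibers are the $\PGL(V)$-orbits. In particular, $\FF_{27,1}$ is birational to $\cZ/\PGL(V)$.
\end{theorem}
\begin{proof}
Let $S\subset Z_f$ and $S'\subset Z_{f'}$ be components, with $f,f'\in U$, and let $\varphi:S\to S'$ be an isomorphism of polarized surfaces. The bundles $\cE|_S$ and $\varphi^*(\cE|_{S'})$ are stable with the same Mukai vector, and their Euler pairing is $2$ by \eqref{chi}. By Serre duality there is a non-zero map between them in one direction or the other, and by stability it is an isomorphism. The same holds for $\cF$.

By Proposition \ref{recover}(2), these isomorphisms induce an automorphism of $V=\Hom(\cE,\cF)$. The tensor attached to a point $p\in S$ is the evaluation map $\Hom(\cE,\cF)\otimes\cE_p\to\cF_p$. Hence $\varphi$ is the restriction to $S$ of the action on $N$ of some $g\in\PGL(V)$. The quartic $g^{-1}f'$ is then apolar to every point of $S$, so $f'=gf$ in $\PP^{34}$ by Proposition \ref{recover}(3).

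Thus the fibers of $\Phi$ are orbits, and its image has dimension at least $36-15=21$. Since $\FF_{27,1}$ is irreducible of dimension $21$, the map $\Phi$ is dominant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Part (1) is Proposition \ref{surface} and Theorem \ref{K3}. In part (2), existence follows from the dominance of $\Phi$, and uniqueness was shown in the preceding proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
By Lemma \ref{plane}, the quotient $N/\PGL(V)$ is birational to
$$B:=\Hilb^{10}(\PP^2)/\PGL(E).$$
A general set of ten points in the plane has no projective automorphisms. By the same lemma, $\PGL(V)$ therefore acts generically freely on $N$. Scalars act trivially on $S^4V\otimes\det V^*$, so the bundle $\cJ^\perp\otimes\det V^*$ is $\PGL(V)$-linearized, and it descends to a vector bundle on a dense open subset of $B$. By Theorem \ref{birational}, $\FF_{27,1}$ is birational to $B\times\PP^9$.

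The generic fiber of $\Hilb^{10}(\PP^2)\dashrightarrow B$ is a $\PGL_3$-torsor over $\CC(B)$. Its Severi--Brauer surface carries the universal zero-cycle of degree ten. Since ten is prime to three, the torsor is trivial. Hence $B\times\PP^8$ is birational to $\Hilb^{10}(\PP^2)$, which is rational \cite{Ma}. We conclude that $\FF_{27,1}$ is birational to $\Hilb^{10}(\PP^2)\times\PP^1$, so it is rational. It dominates $\FF_{27}$, which is therefore unirational.
\end{proof}

\begin{rmk}
The variety $\cZ$ is defined over $\mathbb Q$, and its rational points are Zariski dense. The component of $Z_f$ through a rational point is also defined over $\mathbb Q$. Thus the polarized K3 surfaces of degree $52$ that are defined over $\mathbb Q$ and have a rational point are Zariski dense in $\FF_{27}$.
\end{rmk}

\begin{rmk}
Theorem \ref{thmA} gives a dominant, generically finite rational map from $\FF_{27}$ to the moduli space $\FF_3$ of quartic surfaces. Its degree is the number of connected components of $Z_f$ for general $f$. Our arguments do not use this number, and we have not determined it.
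\end{rmk}

\end{document}
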